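\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\E{\mathbb E}\def\P{\mathbb P}
\def\F{\mathscr F}\def\M{\mathcal M}\def\vv{\varepsilon}
\def\<{\langle}\def\>{\rangle}\def\bb{\mathbf b}\def\ww{\mathbf w}

\title{\bf Krylov's Estimate and the Failure of Harnack Inequalities for SPDEs with Measurable Multiplicative Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The theory of diffusions with measurable, uniformly elliptic coefficients rests on Krylov's estimate and on the Krylov--Safonov theorem. We determine whether these results extend to equations driven by multiplicative space-time white noise. Krylov's estimate does, with no regularity assumption on the noise coefficient. Hence every system of stochastic heat equations on the circle with bounded measurable coefficients and uniformly elliptic noise has a weak solution. The Krylov--Safonov theorem does not: for large systems there is no Harnack inequality, log-Harnack inequality or modulus of continuity that depends on the ellipticity bounds alone. Uniqueness in law and the Feller property fail for a coefficient that is arbitrarily close to the identity and smooth except at one point.
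\end{abstract}

\section{Introduction}

Let $\T=\R/\Z$, let $d\ge1$, and let $W$ be an $\R^d$-valued space-time white noise on $[0,\infty)\times\T$. We study the system
\begin{equation}\label{E}
\partial_tu=\tfrac12\partial_x^2u+b(t,x,u)+\sigma(t,x,u)\dot W,\qquad u(0,\cdot)=u_0\in C(\T;\R^d),
\end{equation}
under the following conditions, where $0<\lambda\le\Lambda<\infty$.
\begin{enumerate}
\item[{\bf(A1)}] $b$ is a Borel function with values in $\R^d$, and $|b|\le\Lambda$.
\item[{\bf(A2)}] $\sigma$ is a Borel function with values in $\R^{d\times d}$, and $\lambda I\le\sigma\sigma^*\le\Lambda I$.
\end{enumerate}
Write $p_t$ for the heat kernel of $\frac12\partial_x^2$ on $\T$. A \emph{weak solution} is a continuous adapted field $u$, on some filtered probability space carrying a white noise $W$, such that
$$u(t,x)=p_t*u_0(x)+\int_0^t\!\!\int_\T p_{t-s}(x-y)\big\{b(s,y,u(s,y))\,dy\,ds+\sigma(s,y,u(s,y))\,W(ds,dy)\big\}.$$

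For Lipschitz coefficients depending on $u$ only, the theorem of Wang and Zhang \cite{WZ} gives the log-Harnack inequality
\begin{equation}\label{LH}
P_t\log f(\phi)\le\log P_tf(\psi)+C(t)\|\phi-\psi\|_{L^2}^2
\end{equation}
for the associated semigroup on $L^2(\T;\R^d)$. Their constant depends on the Lipschitz norm of $\sigma$. It is natural to ask what non-degeneracy gives by itself. For diffusions in $\R^d$ the answer has two parts. Krylov's estimate \cite{K} bounds the occupation measure of any uniformly elliptic It\^o process, and it yields weak solutions for measurable coefficients. The Harnack inequality of Krylov and Safonov \cite{KS} gives a H\"older bound for $P_tf$ in terms of $\|f\|_\infty$ and the ellipticity constants.

For \eqref{E}, the results known to us need some continuity of $\sigma$. Measurable drifts were treated in \cite{BGP} for regular $\sigma$. Densities were obtained for H\"older coefficients in \cite{FP} and under a logarithmic modulus of continuity in \cite{BC}. For the scalar equation, pathwise uniqueness holds above the H\"older exponent $3/4$ \cite{MP}, and uniqueness can fail below it when $\sigma$ vanishes \cite{MMP}. Han showed that ellipticity restores uniqueness in law, first above the exponent $2/3$, systems included \cite{H1}, and then in the full H\"older range \cite{H2}.

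Here we drop continuity altogether. Our first result is Krylov's estimate. Its classical proof uses the Monge--Amp\`ere equation and It\^o's formula for the process itself, and $t\mapsto u(t,x)$ is not a semimartingale. Our proof is different, and it applies to any kernel $G:(0,T]\times\T^m\to\R$, $m\ge0$, with the following property. Here $|x|$ is the distance to $0$ in $\T^m$.
\begin{enumerate}
\item[{\bf(K)}] There are constants $H,\nu,c_G>0$ such that
$$G(t,x)^2\le c_G\,t^{2H-1-m\nu}(1+t^{-\nu}|x|)^{-m-1},\qquad\int_{\T^m}G(t,x)^2dx\ge c_G^{-1}t^{2H-1}.$$
\end{enumerate}
The kernel $p_t$ satisfies {\bf(K)} with $H=\frac14$, $\nu=\frac12$. More generally, so does the heat kernel of $-(-\Delta)^\alpha$ on $\T^m$ in the whole range $\alpha>m/2$ that appears in \cite{WZ}, with $\nu=\frac1{2\alpha}$ and $2H=1-m\nu$. The one-dimensional wave kernel has $H=\nu=1$. For $m=0$ the space variable is absent, and $G(t)=t^{H-1/2}$ gives stochastic Volterra processes.

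\begin{thm}\label{T1}
Assume {\bf(K)}. Let $W$ be an $\R^d$-valued white noise on $[0,T]\times\T^m$ and let $g$ be a deterministic Borel function. Let $\mathsf b,\theta$ be any predictable fields with values in $\R^d$ and $\R^{d\times d}$ such that $|\mathsf b|\le\Lambda$ and $\lambda I\le\theta\theta^*\le\Lambda I$. Put
$$u(t,x)=g(t,x)+\int_0^t\!\!\int_{\T^m}G(t-s,x-y)\big\{\mathsf b(s,y)\,dy\,ds+\theta(s,y)\,W(ds,dy)\big\}.$$
There are finite constants $p>1$ and $C$, depending only on $d,m,\lambda,\Lambda,T,H,\nu,c_G$, such that for every Borel $f\ge0$,
\begin{equation}\label{KR}
\E\int_0^T\!\!\int_{\T^m}f(t,x,u(t,x))\,dx\,dt\le C\|f\|_{L^p([0,T]\times\T^m\times\R^d)}.
\end{equation}
\end{thm}

\begin{cor}\label{C1}
Assume {\bf(A1)} and {\bf(A2)}.
\begin{enumerate}
\item[$(1)$] Equation \eqref{E} has a weak solution for every $u_0\in C(\T;\R^d)$.
\item[$(2)$] For any weak solution and almost every $(t,x)$, the law of $u(t,x)$ has a density $\rho(t,x,\cdot)$. For every $T$ there is $q>1$ with $\rho\in L^q([0,T]\times\T\times\R^d)$.
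\item[$(3)$] Let $b_n,\sigma_n$ satisfy {\bf(A1)} and {\bf(A2)} with the same constants. Suppose that $b_n\to b$ and $\sigma_n\sigma_n^*\to\sigma\sigma^*$ almost everywhere, and that the initial data converge uniformly to $u_0$. Then any sequence of corresponding weak solutions is tight in $C([0,\infty)\times\T;\R^d)$, and every limit point is the law of a weak solution of \eqref{E}.
\end{enumerate}
\end{cor}

The second result shows that the other half of the finite-dimensional theory is false. Arbitrarily close initial data can lead to macroscopically different phases.

\begin{thm}\label{T2}
There are absolute constants $C_0,c_0,t_0>0$ with the following property. For $\vv\in(0,\frac12]$ and even $d\ge C_0\vv^{-2}$, there exist diagonal coefficients $\sigma_\delta:\R^d\to\R^{d\times d}$ $(\delta\ge0)$, unit vectors $e_\pm\in\R^d$, and continuous functions $F_t:L^2(\T;\R^d)\to[-1,1]$ such that:
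\begin{enumerate}
\item[$(1)$] $(1-\vv)I\le\sigma_\delta\sigma_\delta^*\le(1+\vv)I$. The coefficient $\sigma_0$ is homogeneous of degree $0$ and smooth on $\R^d\setminus\{0\}$. For $\delta>0$, $\sigma_\delta\in C_b^\infty$ and $\sigma_\delta(v)=\sigma_0(v)$ when $|v|\ge\delta/2$.
\item[$(2)$] For every $\delta>0$, every weak solution of \eqref{E} with $b=0$, $\sigma\in\{\sigma_0,\sigma_\delta\}$ and $u_0\equiv\delta e_\pm$ satisfies
\begin{equation}\label{PH}
\P\big(\pm F_t(u(t,\cdot))\ge\tfrac12\big)\ge1-e^{-c_0/\sqrt t},\qquad0<t\le t_0.
\end{equation}
\end{enumerate}
\end{thm}

\begin{cor}\label{C2}
Take $\vv,d,\sigma_\delta$ as in Theorem \ref{T2}, and $b=0$.
\begin{enumerate}
\item[$(1)$] Let $P^\delta_t$ be the semigroup for $\sigma_\delta$, $\delta>0$. There are no constants $C<\infty$, $\alpha>1$ and no function $\Psi$ with $\Psi(t,0+)=0$ for which either
\begin{align*}
P^\delta_t\log f(\phi)&\le\log P^\delta_tf(\psi)+C+\Psi(t,\|\phi-\psi\|_\infty)\quad\text{or}\\
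(P^\delta_tf(\phi))^\alpha&\le P^\delta_tf^\alpha(\psi)\,e^{C+\Psi(t,\|\phi-\psi\|_\infty)}
\end{align*}
holds for all $\delta,t,\phi,\psi$ and all bounded Borel $f>0$.
\item[$(2)$] For $\sigma=\sigma_0$, no selection of weak solutions has the Feller property.
\item[$(3)$] For $\sigma=\sigma_0$ and $u_0=0$, there are two weak solutions with mutually singular laws.
\end{enumerate}
\end{cor}

Each $P_t^\delta$ satisfies \eqref{LH}, so for systems the dependence of $C(t)$ on the regularity of $\sigma$ cannot be removed. The phenomenon is infinite-dimensional. Uniqueness can also fail for measurable diffusions in $\R^d$ \cite{N}, but the Krylov--Safonov bound still holds there, and a single discontinuity never destroys uniqueness \cite{CEF}. We do not decide uniqueness for measurable $\sigma$ when $d$ is small, in particular when $d=1$. We also do not identify the best $p$ in \eqref{KR}.

The paper is arranged as follows. Section 2 gives a density bound for martingales in $\R^d$. It starts from the It\^o expansion that Al\`os \cite{A} used for stochastic volatility models, and it is close in spirit to the Carleson measure criterion of Fefferman, Kenig and Pipher \cite{FKP}. Section 3 proves Theorem \ref{T1}, and Section 4 deduces Corollary \ref{C1}. Section 5 proves Theorem \ref{T2} and Corollary \ref{C2} by a Peierls-type argument, of the kind used by Toom \cite{T} for noisy cellular automata. Throughout, $c$ and $C$ denote positive constants that may change from line to line.

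\section{A finite dimensional estimate}

The terminal value of a uniformly elliptic martingale can have a singular law \cite{FK}. We show that this happens only if the forecast of its remaining variance is revised by an infinite total amount, measured on a relative scale. For a matrix-valued continuous martingale $N$, let $[N]$ be the sum of the quadratic variations of its entries. Let $\gamma_\Sigma$ be the centred Gaussian density with covariance $\Sigma$, and let $\M$ be the Hardy--Littlewood maximal operator on $\R^d$.

\begin{prp}\label{P}
Consider a filtration in which $\F_0$ is trivial and all martingales are continuous. Let $(M_\tau)_{\tau\in[0,1]}$ be an $\R^d$-valued martingale with $M_0=0$ and $\lambda I\,d\tau\le d\<M\>_\tau\le\Lambda I\,d\tau$. Put
$$N_\tau=\E(\<M\>_1|\F_\tau),\qquad A_\tau=\int_0^\tau\frac{d[N]_s}{(1-s)^2}.$$
There is $C=C(d,\lambda,\Lambda)$ such that for every $l>0$ and every Borel set $B\subset\R^d$,
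$$\P(M_1\in B,\ A_1<l)\le Ce^{Cl}|B|^{1/2}.$$
\end{prp}

\begin{proof}
Write $r=r_\tau=\sqrt{1-\tau}$ and $\Sigma_\tau=N_\tau-\<M\>_\tau$, so that $\lambda r^2I\le\Sigma_\tau\le\Lambda r^2I$. Fix $\tau_*<1$ and define
$$\zeta_l=\tau_*\wedge\inf\{\tau:A_\tau\ge l\},\qquad V_l=M_{\zeta_l}+\Sigma_{\zeta_l}^{1/2}\xi,$$
where $\xi$ is an independent standard Gaussian vector. The density of $V_l$ is
$$\rho_l(v)=\E\gamma_{\Sigma_{\zeta_l}}(v-M_{\zeta_l}).$$
Put $X(l)=\|\rho_l\|_2$ and $Y(l)=\int_0^lX(l')dl'$. The function $X$ is bounded because $\tau_*<1$. We show that $X(l)\le Ce^{Cl}$ with $C$ independent of $\tau_*$.

(a) \emph{Two comparisons.} Let $k_\tau(v)=r^{-d}1_{\{|v-M_\tau|\le r\}}$. Then $k_\tau(v)\le C\gamma_{\Sigma_\tau}(v-M_\tau)$, so the change of variable $l'=A_\tau$ gives
\begin{equation}\label{2.1}
w(v):=\E\int_0^{\zeta_l}k_\tau(v)\,dA_\tau\le C\int_0^l\rho_{l'}(v)\,dl',\qquad\|w\|_2\le CY(l).
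\end{equation}
On $\{\tau<\zeta_l\}$ we have $\E(|V_l-M_\tau|^2|\F_\tau)\le Cr^2$. By Chebyshev's inequality,
$$\P(|M_\tau-v|\le r,\ \tau<\zeta_l)\le2\P(|V_l-v|\le Cr).$$
Therefore
\begin{equation}\label{2.2}
\E\big(k_\tau(v)1_{\{\tau<\zeta_l\}}\big)\le C\M\rho_l(v).
\end{equation}

(b) \emph{It\^o's formula.} Let $\|f\|_2=1$ and $U(y,\Sigma)=\gamma_\Sigma*f(y)$. We have $\partial_\Sigma U=\frac12D^2U$, where $D$ is the derivative in $y$, and $d\Sigma=dN-d\<M\>$. In It\^o's formula for $U(M,\Sigma)$ the two terms containing $d\<M\>$ thus cancel. All derivatives of $U$ are bounded for $\tau\le\tau_*$, so
\begin{equation}\label{2.3}
\begin{split}
\int f\rho_l=U(0,\Sigma_0)&+\frac12\sum_{i,j,k}\E\int_0^{\zeta_l}D_{ijk}U\,d\<M^i,N^{jk}\>\\
&+\frac18\sum_{i,j,k,n}\E\int_0^{\zeta_l}D_{ijkn}U\,d\<N^{ij},N^{kn}\>.
\end{split}
\end{equation}
The first term is at most $C$.

Set $\Gamma_r(v)=r^{-d}e^{-|v|/r}$ and $f_r=\Gamma_r*|r\nabla\gamma_{\lambda r^2I/2}*f|$. By Young's inequality and Plancherel's theorem, the square function $Sf=(\int_0^1f_r^2\,dr/r)^{1/2}$ satisfies $\|Sf\|_2\le C$. Factor $\gamma_\Sigma=\gamma_{\Sigma-\lambda r^2I/2}*\gamma_{\lambda r^2I/2}$ and put one derivative on the second factor. For $|v-M_\tau|\le r$ this gives
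$$r^3|D^3U(M_\tau,\Sigma_\tau)|\le Cf_r(v).$$
For the same $v$ we also have $r^4|D^4U(M_\tau,\Sigma_\tau)|\le C\Gamma_r*|f|(v)\le C\M f(v)$. We average both bounds over $v$ with the weight $k_\tau(v)$.

Since $d[N]=r^4dA$, the last term of \eqref{2.3} is at most $C\int\M f\cdot w\le CY(l)$. For the middle term, the Kunita--Watanabe inequality and \eqref{2.2} give the bound
\begin{align*}
&C\int_{\R^d}\Big(\E\int_0^{\zeta_l}f_r(v)^2k_\tau(v)\frac{d\tau}{r^2}\Big)^{1/2}\Big(\E\int_0^{\zeta_l}k_\tau(v)\,dA_\tau\Big)^{1/2}dv\\
&\qquad\le C\int_{\R^d}Sf\,(\M\rho_l)^{1/2}w^{1/2}\le C\sqrt{X(l)Y(l)}.
\end{align*}
Here and above we used the $L^2$-boundedness of $\M$ and \eqref{2.1}.

(c) \emph{Conclusion.} Taking the supremum over $f$ yields $X\le C+CY+C\sqrt{XY}$, and hence $X\le C+CY$. Gronwall's lemma gives $X(l)\le Ce^{Cl}$. On $\{A_1<l\}$ we have $\zeta_l=\tau_*$, and $V_l\to M_1$ as $\tau_*\uparrow1$. Fatou's lemma proves the assertion for open $B$, and outer regularity extends it to Borel sets.
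\end{proof}

\section{Proof of Theorem \ref{T1}}

We begin with some reductions. A linear change of time allows us to take $T=1$, and translating $f$ allows us to take $g=0$. The drift can be removed by Girsanov's theorem. Since $\theta^{-1}\mathsf b$ is bounded, the Cauchy--Schwarz inequality shows that this only replaces $p$ by $2p$. So let $\mathsf b=0$.

It suffices to prove \eqref{KR} for continuous $f$ with compact support. For such $f$ the left side is continuous in $\theta\in L^2$. We may therefore assume that $\theta=\theta_j$ on $(s_j,s_{j+1}]$ for a finite partition of $[0,1]$, where $\theta_j$ is $\F_{s_j}$-measurable and ranges over finitely many step functions of $y$. Ellipticity is preserved by projecting the values onto a fine net of the compact set $\{\lambda I\le\theta\theta^*\le\Lambda I\}$.

The increments of $W$ after $s_j$ are independent of $\F_{s_j}$. Hence the joint law of $W$ and $\theta$ can be realized with $\theta_j$ a function of $W|_{[0,s_j]}$ and of auxiliary uniform variables independent of $W$. After conditioning on these variables, we may assume that $(\F_s)$ is generated by $W$.

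Write $z=(t,x)$ and $z'=(t',y)$ for points of $Z=[0,1)\times\T^m$. Let $\hat\P=\P\otimes dz$, with expectation $\hat\E$. Put $a=\theta\theta^*$ and
$$\kappa(t)=\int_0^t\!\!\int G(s,y)^2\,dy\,ds\asymp t^{2H}.$$
For $0\le s\le t$ define
$$M^z_s=\int_0^s\!\!\int G(t-t',x-y)\theta(z')\,W(dz'),\qquad N^z_s=\E(\<M^z\>_t|\F_s),$$
and let
$$A^z=\int_0^t\frac{d[N^z]_s}{\kappa(t-s)^2}.$$
Apply Proposition \ref{P} to $M^z/\sqrt{\kappa(t)}$ in the time variable $\tau=1-\kappa(t-s)/\kappa(t)$. Since $M_t^z=u(z)$, we obtain
\begin{equation}\label{3.1}
\P(u(z)\in B,\ A^z<l)\le Ce^{Cl}\kappa(t)^{-d/4}|B|^{1/2}.
\end{equation}

At a single point $z$ there is no uniform bound on $A^z$. On average there is one, because each $a(z')$ is bounded, so its forecast can be revised only by a bounded amount in total.

\begin{lem}\label{L3}
$\hat\P(A^z\ge l)\le Ce^{-cl}$ for all $l>0$.
\end{lem}

\begin{proof}
(a) \emph{Reduction to the forecasts of $a$.} By martingale representation,
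$$\E(a(z')|\F_s)=\E a(z')+\int_0^sh_{s'}(z')\,dW_{s'}.$$
Only finitely many distinct random variables $a(z')$ occur, so joint measurability is clear. Let $\beta_s(z')$ be the squared Hilbert--Schmidt norm of $h_s(z')$. Then $\beta_s(z')=0$ for $s\ge t'$, and
\begin{equation}\label{3.2}
\E\Big(\int_s^1\beta_{s'}(z')\,ds'\,\Big|\,\F_s\Big)\le d\Lambda^2.
\end{equation}
The integrand representing $N^z$ is $\int_{s<t'<t}G(t-t',x-y)^2h_s(z')\,dz'$. We apply the Cauchy--Schwarz inequality with the weight $(t'-s)^{1/2}$, and note that
$$\int_{s<t'<t}G(t-t',x-y)^2(t'-s)^{-1/2}dz'\le C(t-s)^{2H-1/2}.$$
This gives
\begin{equation}\label{3.3}
A^z\le C\int_0^t\!\!\int_{s<t'<t}G(t-t',x-y)^2\frac{(t'-s)^{1/2}}{(t-s)^{2H+1/2}}\,\beta_s(z')\,dz'\,ds.
\end{equation}

(b) \emph{Dyadic decomposition.} For $k\ge0$ let $I_k=(2^{-k-1},2^{-k}]$, $\ell_k=2^{-\lfloor\nu k\rfloor}$ and
$$\omega_k(x)=\ell_k^{-m}(1+|x|/\ell_k)^{-m-1}.$$
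Divide $Z$ into nested half-open dyadic boxes of duration $2^{-k}$ and spatial side $\ell_k$. Let $Q_k(z)$ be the box containing $z$, and let $(t_k,x_k)$ be its lower corner. Define
$$\psi_i(z,z')=2^i\omega_i(x_{i+2}-y)\,1_{\{2^{-i-2}\le t_{i+2}-t'\le2^{-i}\}}.$$
This kernel depends on $z$ only through $Q_{i+2}(z)$. It satisfies $\int\psi_i\,dz'\le C$, and it vanishes unless $2^{-i-2}\le t-t'\le2^{1-i}$.

Suppose that $t-t'\in I_i$ and $t'-s\in I_j$. By {\bf(K)}, the kernel in \eqref{3.3} is then at most
$$C2^{-2Hi}\,2^{-j/2}\,2^{(2H+1/2)(i\wedge j)}\psi_i(z,z')\le C2^{-\eta|i-j|}\psi_i(z,z'),\qquad\eta=2H\wedge\tfrac12.$$
Consequently $A^z\le C\sum_{n\ge0}2^{-\eta n}B^n_1$, where
$$B^n_s=\sum_{|i-j|=n}\int_0^s\!\!\int_Z\psi_i(z,z')1_{I_j}(t'-s')\beta_{s'}(z')\,dz'\,ds'.$$

(c) \emph{A filtration that reveals $z$ gradually.} Fix $n$ and set $T_k=t_k-2^{n+3-k}$. Then $T_0<0$ and $T_k\uparrow t$. For $s<t$ put $k(s)=\min\{k:T_k>s\}$. The box $Q_{k(s)}(z)$ lies in $\{t>s\}$, and $k(s)$ is constant on it. These boxes partition $\{t>s\}$, and they shrink as $s$ increases. Let $\hat\F_s$ be generated by $\F_s$, these boxes, and the Borel subsets of $\{t\le s\}$. This is a filtration on $\Omega\times Z$.

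The term $(i,j)$ of $B^n_s$ vanishes unless $s\ge t-3\cdot2^{n-i}$. In that case $s\ge T_{i+1}$, so either $s\ge t$ or $k(s)\ge i+2$. Hence $B^n$ is adapted to $(\hat\F_s)$. We claim that
\begin{equation}\label{3.4}
\hat\E(B^n_1-B^n_s|\hat\F_s)\le C(n+1),\qquad s\in[0,1].
\end{equation}
The increment is zero on $\{t\le s\}$. Consider a box $Q=Q_k(z)$ with $k=k(s)$. On $Q$ we have $t-s\le t-T_{k-1}\le2^{n+5-k}$. A term that increases after time $s$ requires $2^{-i-2}\le t-t'<t-s$, and so $i>k-n-7$. There are at most $2(n+7)$ such pairs $(i,j)$ with $i<k$. By \eqref{3.2}, each contributes at most $C$ to \eqref{3.4}.

For $i\ge k$ we have, uniformly in $i$,
$$\frac1{|Q|}\int_Q\psi_i(z,z')\,dz\le C2^k\omega_k(x_k-y)1_{\{|t_k-t'|\le2^{1-k}\}}=:\Psi_Q(z').$$
Indeed, if $|x_k-y|\le C\ell_k$, this follows from $\int\omega_i\le C$. Otherwise it follows from $\omega_i(x)\le\ell_k|x|^{-m-1}$. Now $\int\Psi_Q\le C$ and $\sum_{|i-j|=n}1_{I_j}\le2$. By \eqref{3.2}, all the terms with $i\ge k$ together contribute at most $C$. This proves \eqref{3.4}.

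(d) \emph{Moments.} We use the energy inequality \cite[Chapter VI]{DM}: if $B$ is continuous, adapted and increasing, with $B_0=0$ and $\hat\E(B_1-B_s|\hat\F_s)\le K$ for all $s$, then $\hat\E B_1^q\le q!K^q$ for all integers $q\ge1$. Summing over $n$ gives $\|A^z\|_{L^q(\hat\P)}\le Cq$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\mu$ be the law of $(z,u(z))$ under $\hat\P$, and let $B\subset Z\times\R^d$ be a Borel set with sections $B_z$. Discard the event $\{t<e^{-l}\}\cup\{A^z\ge l\}$ and use \eqref{3.1} on its complement. By Lemma \ref{L3},
$$\mu(B)\le Ce^{-cl}+Ce^{Cl}\int_Z|B_z|^{1/2}dz\le Ce^{-cl}+Ce^{Cl}|B|^{1/2}.$$
Optimizing in $l$ gives $\mu(B)\le C|B|^\alpha$ for some $\alpha\in(0,1)$. If $p>1/\alpha$ and $\|f\|_p=1$, then
$$\int f\,d\mu\le1+\int_1^\infty\mu(f>s)\,ds\le1+C\int_1^\infty s^{-p\alpha}ds<\infty.$$
This is \eqref{KR}.
\end{proof}

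\section{Application to SPDEs with measurable coefficients}

\begin{proof}[Proof of Corollary \ref{C1}]
Assertion (2) is the dual form of \eqref{KR}.

For (3), let $u_n$ be the solutions, and put $a_n=\sigma_n\sigma_n^*$ and $a=\sigma\sigma^*$. The coefficients are uniformly bounded, so the Burkholder--Davis--Gundy inequality and Kolmogorov's criterion give tightness and uniform moment bounds. Along a subsequence we may assume, by Skorokhod's theorem, that $u_n\to u$ locally uniformly almost surely. The bound \eqref{KR} passes to $u$, first for continuous $f$ with compact support and then for all Borel $f\ge0$.

Fix $T$ and $R$, and let $D_R=[0,T]\times\T\times\{|v|\le R\}$. Let $\tilde a$ be continuous and bounded by a constant depending only on $d$ and $\Lambda$. Applying \eqref{KR} to $u_n$ and to $u$, and using the second moment bound outside $D_R$, we get
$$\limsup_{n\to\infty}\E\int_0^T\!\!\int_\T|a_n(\cdot,u_n)-a(\cdot,u)|\le C\|a-\tilde a\|_{L^p(D_R)}+CR^{-2}.$$
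The right side can be made arbitrarily small. So $a_n(\cdot,u_n)\to a(\cdot,u)$ in $L^1$, and likewise $b_n(\cdot,u_n)\to b(\cdot,u)$.

We can now pass to the limit in the martingale problem. For smooth $\phi:\T\to\R^d$, the process
$$m_t(\phi)=\<u(t)-u_0,\phi\>-\int_0^t\big\{\<u(s),\tfrac12\phi''\>+\<b(s,\cdot,u),\phi\>\big\}ds$$
is a continuous martingale in the filtration of $u$, with quadratic variation $\int_0^t\<a(s,\cdot,u)\phi,\phi\>ds$. Thus $m$ extends to an orthogonal martingale measure. By L\'evy's theorem, $W=\int\sigma(\cdot,u)^{-1}dm$ is a white noise. The equivalence of the distributional and mild formulations \cite{W} shows that $u$ is a weak solution.

For (1), let $b_n$ and $a_n$ be mollifications of $b$ and $a$, and take $\sigma_n=a_n^{1/2}$. These coefficients are Lipschitz and satisfy {\bf(A1)} and {\bf(A2)}. The corresponding equations have solutions \cite{W}, and (3) applies.
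\end{proof}

\section{Proof of Theorem \ref{T2}}

We split the components into two blocks and give slightly more noise to the block that is currently larger. Either block can then stay ahead. In finite dimensions a rare fluctuation would reverse the order at one of the infinitely many small time scales. Here such a fluctuation is local in space, and it is corrected at larger scales. All constants in this section are absolute.

\subsection{The coefficients}

Let $d=2n$, $J=\operatorname{diag}(I_n,-I_n)$ and $q(v)=\<v,Jv\>$. Write $\operatorname{cl}(y)=(-1)\vee(y\wedge1)$. Let $\chi$ be the convolution of $y\mapsto\operatorname{cl}(1.1y)$ with an even smooth probability density supported in $[-0.01,0.01]$. Then $\chi$ is odd, $|\chi|\le1$, and $\chi=1$ near $1$. Moreover,
\begin{equation}\label{5.1}
1-\chi(y)\le\big(1.1(1-y)-0.08\big)^+,\qquad\chi(y)=1\ \Rightarrow\ y\ge0.9.
\end{equation}
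Choose a smooth $\zeta:[0,\infty)\to[0,1]$ that vanishes near $0$ and equals $1$ on $[\frac12,\infty)$. Define $S_0(0)=0$ and
$$S_0(v)=\chi\Big(\frac{q(v)}{\vv|v|^2}\Big),\qquad S_\delta(v)=\zeta(|v|/\delta)S_0(v),\qquad\sigma_\delta=(I+\vv S_\delta J)^{1/2}.$$
Assertion (1) of the theorem is clear. Choose unit vectors $e_\pm$ with $q(e_\pm)=\pm\vv$ that are exchanged when the two blocks are swapped. Let $\kappa(t)=\int_0^t\int p_s(y)^2dy\,ds$, so that $\kappa(t)\asymp\sqrt t$ for $t\le1$, and put
$$F_t(\phi)=\int_\T\operatorname{cl}\Big(\frac{2q(\phi(x))}{\vv d\kappa(t)}\Big)dx.$$
Swapping the blocks preserves the equation and changes the sign of $F_t$. It is therefore enough to treat $u_0\equiv\delta e_+$.

Let $u$ be a weak solution, and let $S\in\{S_0,S_\delta\}$ correspond to its coefficient. For $z=(t,x)$ with $0<t\le1$, define
$$D(z)=1-S(u(z))\in[0,2],\qquad V(t)=\delta^2+d\kappa(t),$$
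and introduce the Markov kernel
$$\Pi(z,dz')=\kappa(t)^{-1}p_{t-t'}(x-y)^21_{\{0<t'<t\}}\,dz',\qquad z'=(t',y).$$
Define random fields $R_I$ and $R_J$ by
\begin{equation}\label{5.2}
|u(z)|^2=V(1+R_I),\qquad q(u(z))=\vv V-\vv d\kappa(t)\,\Pi D(z)+VR_J.
\end{equation}
The process $M^z_s=p_{t-s}*u(s,\cdot)(x)$ is a martingale from $\delta e_+$ to $u(z)$. We have $\operatorname{tr}(\sigma\sigma^*)=d$ and $\operatorname{tr}(J\sigma\sigma^*)=\vv dS$. It\^o's formula therefore gives, for each $z$, almost surely,
\begin{equation}\label{5.3}
R_B(z)=\frac2{V(t)}\int_0^t\<BM^z_s,dM^z_s\>,\qquad B\in\{I,J\}.
\end{equation}

Call $z$ \emph{bad} if $|R_I(z)|\vee|R_J(z)|>\vv/100$, and let $\bb(z)$ be the indicator of this event. Suppose that $z$ is not bad. By \eqref{5.2}, $|u(z)|\ge\delta/2$, so $S=S_0$ at $u(z)$, and
$$1-\frac{q(u(z))}{\vv|u(z)|^2}\le\Pi D(z)+0.016.$$
Together with \eqref{5.1}, this yields the pathwise inequality
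\begin{equation}\label{5.4}
D\le(1.1\,\Pi D-0.06)^++2\bb.
\end{equation}

\subsection{Bad points are rare}

We use no independence property of the solution, only martingale inequalities.

\begin{lem}\label{L5}
Let $z_i=(t_i,x_i)$, $1\le i\le N$, with $t_i\le\frac14$. Suppose that the arcs with centres $x_i$ and radii $\ell_i=\sqrt{t_i}$ are disjoint. Then
$$\E\prod_{i=1}^N\bb(z_i)\le\varpi^N,\qquad\varpi=10e^{-c\vv^2d}.$$
\end{lem}

\begin{proof}
Let $\varphi_i(s,y)=\kappa(t_i)^{-1/2}p_{t_i-s}(x_i-y)1_{\{0<s<t_i\}}$. For $t_j\le t_i$,
$$\<\varphi_i,\varphi_j\>_{L^2}=\frac1{\sqrt{\kappa(t_i)\kappa(t_j)}}\int_0^{t_j}p_{t_i+t_j-2s}(x_i-x_j)\,ds\le C\Big(\frac{\ell_j}{\ell_i}\Big)^{3/2}e^{-|x_i-x_j|/(2\ell_i)}.$$
For fixed $i$, disjointness of the arcs bounds the sum over $\{j:\ell_j\le\ell_i\}$ by $C\ell_i^{-1}\int_\R e^{-|y|/(2\ell_i)}dy\le C$. For fixed $j$ and $k\ge0$, the points with $2^k\ell_j\le\ell_i<2^{k+1}\ell_j$ are $2^{k+1}\ell_j$-separated, so they contribute at most $C2^{-3k/2}$. The Gram matrix thus has bounded row sums, and
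\begin{equation}\label{5.5}
\Big\|\sum_ic_i\varphi_i\Big\|_{L^2}^2\le C\sum_ic_i^2.
\end{equation}

Let $L>0$ be a constant to be chosen. Let $\tau_i$ be the first time at which $|M^{z_i}_s-\delta e_+|^2=Ld\kappa(t_i)$, or $t_i$ if there is no such time. Put
$$X_i=\kappa(t_i)^{-1/2}(M^{z_i}_{\tau_i}-\delta e_+).$$
Fix a set $E\subset\{1,\dots,N\}$. For $\xi_i\in\R^d$, the sum $\sum_{i\in E}\<\xi_i,X_i\>$ is the terminal value of a continuous martingale. Its quadratic variation is at most $\frac32\|\sum|\xi_i|\varphi_i\|_{L^2}^2\le C\sum|\xi_i|^2$, by \eqref{5.5}. Hence
$$\E\exp\Big(\sum_{i\in E}\<\xi_i,X_i\>\Big)\le\exp\Big(C\sum_{i\in E}|\xi_i|^2\Big).$$
Integrating in $\xi$ against a centred Gaussian law of small variance gives $\E\exp(c\sum_{i\in E}|X_i|^2)\le e^{d|E|}$. With $L=2/c$ we obtain
$$\P(\tau_i<t_i\text{ for all }i\in E)\le e^{-d|E|}.$$

For $B\in\{\pm I,\pm J\}$, let $\tilde R_B(z_i)$ be the integral in \eqref{5.3} stopped at $\tau_i$. Before $\tau_i$ we have $|M^{z_i}|\le C\sqrt{V(t_i)}$. The integrand of $\tilde R_B(z_i)$ with respect to $W$ therefore has norm at most $Cd^{-1/2}\varphi_i$. By \eqref{5.5}, $\sum_{i\in E}\tilde R_B(z_i)$ has quadratic variation at most $C|E|/d$. The exponential martingale inequality gives
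$$\P\big(\tilde R_B(z_i)>\vv/100\text{ for all }i\in E\big)\le e^{-c\vv^2d|E|}.$$

A bad point $z_i$ has $\tau_i<t_i$, or has $\tilde R_B(z_i)>\vv/100$ for one of the four matrices $B$. If all $N$ points are bad, one of these five alternatives holds for at least $N/5$ of them. A union bound gives probability at most $5\cdot2^Ne^{-c\vv^2dN/5}$.
\end{proof}

\subsection{Errors are corrected}

Let $\ww=\bb\vee1_{\{D>0\}}$. Fix a large integer $k$, to be chosen below, and put $m_0=0.01\,(1.1)^{-k}$.

Suppose that $D(z)>0$ and that $z$ is not bad. By \eqref{5.4}, $1.1\,\Pi D(z)>0.06$. Iterating the bound $D\le1.1\,\Pi D+2\bb$ gives
$$0.06<(1.1)^k\Pi^kD(z)+2\sum_{i=1}^{k-1}(1.1)^i\Pi^i\bb(z).$$
Since $D\le2\ww$, it follows that, whether or not $z$ is bad,
\begin{equation}\label{5.6}
\ww(z)=1\quad\Longrightarrow\quad\Pi^k\ww(z)+\sum_{i=0}^{k-1}\Pi^i\bb(z)\ge3m_0.
\end{equation}

We now truncate these kernels. Let $K(z,\cdot)$ be the restriction of $\Pi^k(z,\cdot)$ to
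$$\{t'\le(4/5)^kt,\ |y-x|\le k\sqrt t\},$$
and let $K_0(z,\cdot)$ be the restriction of $\sum_{i=0}^{k-1}\Pi^i(z,\cdot)$ to $\{|y-x|\le k\sqrt t\}$. Define the \emph{shadow} of $z$ to be the arc
$$\mathcal I(z)=\{y:|y-x|\le2k\sqrt t\}.$$
For large $k$, every point in the support of $K(z,\cdot)$ has its shadow inside $\mathcal I(z)$. For every point $(t',y)$ in the support of $K_0(z,\cdot)$, the arc with centre $y$ and radius $\sqrt{t'}$ lies inside $\mathcal I(z)$.

\begin{lem}\label{L6}
There are $k$ and $t_0$ such that the following holds for all $z$ with $t\le t_0$. The total mass removed by the two truncations is at most $m_0$. For every $z'$ with $t'\le(4/5)^kt$,
$$K\big(z,\{z'':\mathcal I(z'')\cap\mathcal I(z')\ne\emptyset\}\big)\le m_0/2.$$
\end{lem}

\begin{proof}
First replace $\T$ by $\R$, where $p_s^2=(4\pi s)^{-1/2}p_{s/2}$. Let $(T_i,Y_i)$ be the chain with kernel $\Pi$ started at $z$. The ratios $T_{i+1}/T_i$ are independent, with density $\frac12(1-s)^{-1/2}$ on $(0,1)$ and mean $2/3$. Given the times, $Y_i-x$ is centred Gaussian with variance $(t-T_i)/2$. By Markov's inequality and the Gaussian tail bound, the removed mass is at most
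$$(5/6)^k+2(k+1)e^{-k^2}.$$
If the shadows of $z'$ and $z''$ meet, then $z''$ lies in a spatial strip of width $8k(4/5)^{k/2}\sqrt t$ determined by $z'$. The spatial density under $K(z,\cdot)$ is at most $C/\sqrt t$, so this strip has mass at most $Ck(4/5)^{k/2}$.

Both $1.1\cdot\frac56$ and $1.1\sqrt{4/5}$ are less than $1$. We can therefore fix $k$ so that both masses are at most $m_0/4$. As $t\to0$, the law of the first $k$ steps on $\T$, lifted to $\R$, approaches the corresponding law on $\R$ in total variation. So a sufficiently small $t_0$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $t\le t_0$ and suppose that $\ww(z)=1$. By \eqref{5.6} and Lemma \ref{L6}, either $K_0\bb(z)\ge m_0$ or $K\ww(z)\ge m_0$. In the second case, the pairs of points with $\ww=1$ and disjoint shadows have $K\otimes K$-mass at least $m_0^2/2$. Consequently
\begin{equation}\label{5.7}
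\ww(z)\le\frac1{m_0}K_0\bb(z)+\frac2{m_0^2}\iint_{\mathcal I(z')\cap\mathcal I(z'')=\emptyset}\ww(z')\ww(z'')\,K(z,dz')K(z,dz'').
\end{equation}

The field $u$ is continuous, and $S=1$ near $\delta e_+$. Hence $D$ vanishes up to some random time $t_*>0$. Before that time $\ww=\bb\le K_0\bb$, so the second term in \eqref{5.7} is not needed there. Each application of $K$ multiplies time by at most $(4/5)^k$. The iteration of \eqref{5.7} therefore terminates on almost every path. It bounds $\ww(z)$ by a sum of non-negative terms indexed by the finite binary trees.

A tree with $N$ leaves has $N-1$ internal vertices. Its term is $m_0^{-N}(2m_0^{-2})^{N-1}$ times the integral of $\prod_{i=1}^N\bb(z_i)$ against a deterministic measure of mass at most $k^N$. By the nesting of shadows, this measure is carried by configurations that satisfy the hypothesis of Lemma \ref{L5} and whose arcs lie inside $\mathcal I(z)$. There are at most $4^N$ trees with $N$ leaves.

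Now take points $z^1,\dots,z^r$ with times at most $t_0$ and disjoint shadows. Multiply their expansions and apply Lemma \ref{L5} to all the leaves together. This gives
\begin{equation}\label{5.8}
\E\prod_{j=1}^r\ww(z^j)\le\Big(\sum_{N\ge1}(8km_0^{-3}\varpi)^N\Big)^r\le16^{-r},
\end{equation}
provided that $\vv^2d\ge C_0$ for a large absolute constant $C_0$.

Let $r=\lfloor1/(5k\sqrt t)\rfloor$. After decreasing $t_0$, we have $r\ge1$. For each $x$, the points $(t,x+j/r)$, $1\le j\le r$, have disjoint shadows. By Jensen's inequality and \eqref{5.8},
$$\E\exp\Big(r\int_\T\ww(t,x)\,dx\Big)\le\int_\T\E\prod_{j=1}^r\big(1+(e-1)\ww(t,x+j/r)\big)\,dx\le e^{r/8}.$$
Thus $\int_\T\ww(t,x)\,dx\le\frac14$ with probability at least $1-e^{-r/8}$.

Wherever $\ww=0$, \eqref{5.1} and \eqref{5.2} give $q(u)\ge0.9\,\vv|u|^2\ge\frac12\vv d\kappa(t)$, so the integrand defining $F_t$ equals $1$. On the event above, $F_t(u(t,\cdot))\ge\frac34-\frac14=\frac12$. This proves \eqref{PH}.
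\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
(1) Take $f=1+e^{c_0/\sqrt t}1_{\{F_t\ge1/2\}}$. By \eqref{PH},
$$P^\delta_t\log f(\delta e_+)-\log P^\delta_tf(\delta e_-)\ge\frac{c_0}{\sqrt t}-2.$$
Letting $\delta\to0$ and then $t\to0$ contradicts the first inequality. The second would extend to $f=1_{\{F_t\ge1/2\}}$ by monotone approximation. In the limit $\delta\to0$ it would give $(1-e^{-c_0/\sqrt t})^\alpha\le e^{C-c_0/\sqrt t}$, which is false for small $t$.

(2) Fix $t\le t_0$ with $e^{-c_0/\sqrt t}\le\frac16$. For any selection and all $\delta>0$, \eqref{PH} gives $P_tF_t(\delta e_+)\ge\frac14$ and $P_tF_t(\delta e_-)\le-\frac14$. So $P_tF_t$ is discontinuous at $0$, although $F_t$ is bounded and continuous.

(3) By Corollary \ref{C1}(3), the solutions with coefficient $\sigma_\delta$ and initial value $\delta e_\pm$ converge in law, along a sequence $\delta\to0$, to weak solutions $u^\pm$ with coefficient $\sigma_0$ and initial value $0$. The events in \eqref{PH} are closed, so \eqref{PH} holds for $u^\pm$. By the Borel--Cantelli lemma, almost surely $\pm F_{1/j}(u^\pm(1/j,\cdot))\ge\frac12$ for all large $j$. The two laws are therefore mutually singular.
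\end{proof}

\end{document}
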